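\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\BB}{\mathbb B}\newcommand{\CC}{\mathbb C}\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}\newcommand{\KK}{\mathbb K}\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bu}{\mathbf u}\newcommand{\bs}{\mathbf s}\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\fb}{\mathfrak b}\newcommand{\fS}{\mathfrak S}
\newcommand{\reg}{{\operatorname{reg}}}\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Uch}{\operatorname{Uch}}\newcommand{\GL}{\operatorname{GL}}
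\newcommand{\pr}{\operatorname{pr}}\newcommand{\Map}{\operatorname{Map}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tw}[1]{{}^{#1}\!}
\let\ga=\gamma \let\La=\Lambda \let\la=\lambda \let\vhi=\varphi
\let\tht=\theta \let\ze=\zeta \let\al=\alpha \let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Strong symmetry and block orthogonality for $\ZZ_\ell$-spetses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kessar, Malle and Semeraro proved block orthogonality for the principal block of a split $\ZZ_\ell$-spets $\GG(q)$ when $q\equiv1\pmod\ell$, the Weyl group has order prime to $\ell$ and its Hecke algebra is strongly symmetric. We remove these hypotheses. Firstly, we show that the Hecke algebra of every complex reflection group is strongly symmetric. This settles their orthogonality conjecture, and also the parabolic trace conjecture of Brou\'e, Malle and Michel.

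Secondly, we define character values on $\ell$-elements for all $q$, all twists of order prime to $\ell$ and all odd very good primes, and prove orthogonality for every unipotent block. We also treat the three non-rational simple spetses at bad primes.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{KMS1,KMS2,KMS3} Kessar, Malle and Semeraro carry parts of the modular representation theory of finite reductive groups over to spetses. Let $\ell$ be a prime and $\GG=(W\phi,\La)$ a simply connected $\ZZ_\ell$-spets for which $\ell$ is very good. To $\GG$ and a unit $q\in\ZZ_\ell^\times$ they attach a finite $\ell$-group $S$, a fusion system $\cF$ on $S$, centralisers $C_\GG(s)$ for $s\in S$, and a principal block $B_0$ whose characters have polynomial degrees. In \cite{KMS3} they give these characters values on $S$, in a special case, and propose the following analogue of Brauer's orthogonality relation.

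\begin{conj}[{\cite[Conj.~1.1]{KMS3}}]   \label{conj}
 Suppose that $\ell>2$, $\phi=1$, $\ell\nmid|W|$ and $q\equiv1\pmod\ell$. For $s,s'\in S$ the sum $\sum_{\chi\in\Irr(B_0)}\chi(s)\chi(s'^{-1})$ is the dimension of the principal block of $C_\GG(s)$ if $s\sim_\cF s'$, and is zero otherwise.
\end{conj}

Their main result \cite[Thm~1.2]{KMS3} establishes this when the generic Hecke algebra $\cH(W,\bu)$ is \emph{strongly symmetric}. This means that it has a canonical symmetrising trace, which vanishes on suitable lifts of the non-trivial elements of $W$ and restricts to the canonical trace of each parabolic subalgebra. We prove:

\begin{thm}   \label{thm:A}
 The generic Hecke algebra of every finite complex reflection group is strongly symmetric. In particular, Conjecture~\ref{conj} holds.
\end{thm}

The existence of the canonical trace was conjectured in \cite{BMM99}. Its proof was recently completed, case by case and with a computer, by Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP}. The vanishing property is the lifting conjecture of \cite{MM10}. What block orthogonality needs is the restriction property, known as the parabolic trace conjecture. The survey in \cite[\S2.3]{CCPP} records it for the real groups, the infinite series and ten exceptional groups of rank two; see also \cite{CC}. Our proof gives all three properties at once. It uses the freeness theorem for Hecke algebras, but neither \cite{CCPP} nor any further case analysis. The conclusions of \cite[Thm~3.5]{KMS3} and \cite[Thm~1]{KMS2} also become unconditional.

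Conjecture~\ref{conj} concerns only a small part of the range in which $B_0$ is defined. Outside it, values of non-unipotent characters were left open in \cite{KMS3}. We define such values, extending those of \cite{KMS3}, as well as the non-principal unipotent blocks (\S\ref{subsec:table}), and obtain:

\begin{thm}   \label{thm:B}
 Let $\GG=(W\phi,\La)$ be a simply connected $\ZZ_\ell$-spets, where $\ell>2$ is very good for $\GG$ and $\phi$ has order prime to $\ell$. Let $q\in\ZZ_\ell^\times$ have infinite order, and let $B$ be the principal block, or any union of unipotent blocks, of $\GG(q)$. Then for all $s,s'\in S$,
 $$\sum_{\chi\in\Irr(B)}\chi(s)\chi(s'^{-1})=
   \begin{cases}\dim(B(s))&\text{if $s\sim_\cF s'$,}\\0&\text{otherwise,}\end{cases}$$
 where $B(s)$ is the corresponding union of blocks of $C_\GG(s)$. If $B$ is principal then so is $B(s)$.
\end{thm}

Here $\ell$ may divide $|W|$, and $S$ may be non-abelian. Besides Theorem~\ref{thm:A}, the proof uses the Harish-Chandra theories of spetses \cite{Ma26}, stated below as Theorem~\ref{thm:HC}. There are just three simple spetses with non-rational Weyl group for which $\ell$ is not very good: $G_{24}$, $G_{29}$ and $G_{34}$ at $\ell=2$, $5$ and $7$. For these we define a principal block directly and prove the same relation (Theorem~\ref{thm:bad}).

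Theorem~\ref{thm:A} is proved analytically. The eigenvalue problem for Dunkl operators \cite{DO} gives a flat connection of rank $|W|$ whose monodromy factors through $\cH(W,\bu)$. We let the eigenvalue vary too, as for the dynamical equations of \cite{FMTV}. The trace is then a matrix coefficient between the most rapidly decaying solutions of this connection and of its dual. The idea that an extremal solution should generate the monodromy representation has a topological counterpart in Grinberg's work \cite{Gr}. In the proof of Theorem~\ref{thm:B} we adapt two devices from finite reductive groups: the decomposition of the regular character in \cite{BMM93}, and the separation of factors of type~$A$ in \cite{CE94}.

In \S\ref{sec:back} we collect what is needed on Hecke algebras, reflection cosets and unipotent characters. Theorem~\ref{thm:A} is proved in \S\ref{sec:hecke}. In \S\ref{sec:table} we define the partial character tables and prove Theorem~\ref{thm:B}. The bad primes are the subject of \S\ref{sec:bad}.

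\section{Background}   \label{sec:back}

\subsection{Hecke algebras}   \label{subsec:hecke}
Let $W\le\GL(V)$ be a finite complex reflection group and $V^\reg$ the complement of its reflecting hyperplanes. Let $B(W)=\pi_1(V^\reg/W)$, and let $\bpi\in B(W)$ be the class of the full turn $\vartheta\mapsto e^{i\vartheta}y$, $0\le\vartheta\le2\pi$. For a reflecting hyperplane $H$ let $e_H$ be the order of its fixator, $s_H$ its distinguished reflection and $\bs_H$ an associated braid reflection. Put $A=\ZZ[u_{H,j}^{\pm1}]$, where $j\in\ZZ/e_H$ and $H$ is taken up to conjugacy. Then $\cH(W,\bu)$ is the quotient of $A[B(W)]$ by the relations $\prod_j(\bs_H-u_{H,j})=0$. By the \emph{freeness theorem} it is $A$-free of rank $|W|$ (see \cite[Thm~3.1]{KMS2} and the references there).

Let ${}^\vee$ be the automorphism of $A$ inverting all $u_{H,j}$. A \emph{canonical trace} is a symmetrising trace $\tau:\cH(W,\bu)\to A$ which specialises to the usual trace of the group algebra of $W$ and satisfies
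\begin{equation}   \label{eq:dual}
 \tau(b^{-1})^\vee=\tau(b\bpi)/\tau(\bpi)\qquad\text{for all $b\in B(W)$}.
\end{equation}
There is at most one \cite[2.1]{BMM99}. As usual, the Schur elements $f_\vhi$ are those of the canonical trace, so that $\tau=\sum_{\vhi\in\Irr(W)}\vhi/f_\vhi$.

\begin{defn}[{\cite[Def.~3.4]{KMS2}}]   \label{def:strong}
 The algebra $\cH(W,\bu)$ is \emph{strongly symmetric} if the canonical traces $\tau_P$ of $W$ and of all its parabolic subgroups $P$ exist, and
 \begin{enumerate}[\rm(1)]
 \item some section of $B(W)\to W$ containing $1$ gives an $A$-basis of $\cH(W,\bu)$, and $\tau_W$ vanishes on its elements other than $1$;
 \item $\tau_W$ restricts to $\tau_P$ on each parabolic subalgebra.
 \end{enumerate}
\end{defn}

Tits deformation commutes with restriction. So (2) gives the following identity of class functions on $P$, which persists under cyclotomic specialisations:
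\begin{equation}   \label{eq:schur}
 \Res^W_P\sum_{\vhi\in\Irr(W)}\vhi/f_\vhi=\sum_{\la\in\Irr(P)}\la/f_\la.
\end{equation}

\subsection{$\ZZ_\ell$-reflection cosets}   \label{subsec:cosets}
In the rest of this section and in \S\ref{sec:table}, $\GG$, $\ell$ and $q$ are as in Theorem~\ref{thm:B}, and $V=\QQ_\ell\otimes\La$. Let $\ze\in\ZZ_\ell^\times$ be the root of unity congruent to $q$. We view $\GG$ and its subcosets $\HH=W_\HH w$ as subsets of $\GL(V)$, and call $\HH$ a \emph{Levi} if $W_\HH$ is parabolic. For $w\in\GG$ put
$$V_w^0=\ker(w-\ze)\ \subseteq\ V_w=\ker(w_{\ell'}-\ze).$$
The \emph{$\ze$-split Levis} of $\HH$ are the cosets $C_{W_\HH}(U)w$ with $w\in\HH$ and $U\le V_w^0$. A non-empty intersection of them is again one. We call $w$ \emph{elliptic} in $\HH$ if $V_w^0\cap[V,W_\HH]=0$. Each $w\in\HH$ is elliptic in exactly one $\ze$-split Levi of $\HH$, namely $C_{W_\HH}(V_w^0)w$.

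We call $W'w$ \emph{linear} if $W'$ is a Young subgroup of a symmetric group, acting on $[V,W']$ by its reflection representation, and $\ze^{-1}w$ acts there as a permutation normalising $W'$. This depends only on the coset, and passes to $W''w$ for any $w$-stable parabolic subgroup $W''$ of $W'$.

\begin{lem}   \label{lem:good}
 The following hold:
 \begin{enumerate}[\rm(a)]
 \item For $H\le W$ we have $(V/\La)^H=V^H/\La^H$, and likewise for the dual lattice. In particular, stabilisers of elements of $V/\La$ and of $V^*/\La^*$ are parabolic.
 \item Let $W'$ be a parabolic subgroup whose irreducible factors are permuted transitively by $w\in\GG$, and let $V'=[V,W']$. If $V_w\cap V'\ne0$ but $V_w^0\cap V'=0$, then $W'w$ is linear.
 \end{enumerate}
\end{lem}

\begin{proof}
We first show that $\La$ is a summand of a permutation lattice for a Sylow $\ell$-subgroup of $\langle W,\phi\rangle$. This subgroup lies in $W$, and $\La$ is a sum of irreducible lattices \cite[Thm~11.1]{AGMV}. So we may assume $W$ irreducible of order divisible by $\ell$. By \cite[\S2.1, Prop.~2.6]{KMS1}, $W$ is $\fS_n$ with $\ell\nmid n$, or $G(e,p,n)$ with $2\le e\mid\ell-1$, or of type $E$ with $\ell$ good. The first two cases are clear. In type $E$ the Sylow subgroup lies in a reflection subgroup $\fS_{\ell+1}$, whose root lattice is unimodular over $\ZZ_\ell$ and so splits off. This proves the claim. Thus $H^1(H,\La)=H^1(H,\La^*)=0$, which gives (a).

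In (b), $\ell$ is good for $W'$ \cite[Lemma~2.5]{KMS1}. Suppose that the factors of $W'$ are not symmetric groups of degree divisible by $\ell$. Then the projection of $V$ onto $V'$ along $V^{W'}$ preserves $\La$. For $\ell'$-groups and for $G(e,p,n)$ this is seen by averaging over a normal $\ell'$-subgroup without fixed vectors in $V'$. In types $A$ and $E$ the projection is $h^{-1}\sum_s(1-s)$, where $s$ runs over the reflections and the Coxeter number $h$ is prime to $\ell$. So $\La\cap V'\cap V_w$ is a non-zero summand of a permutation lattice for $\langle w_\ell\rangle$. It therefore has a non-zero fixed vector, contradicting $V_w^0\cap V'=0$.

Hence $W'=\fS_m^k$, and $w^k$ acts on the space of the first factor as $\xi\sigma$, with $\sigma\in\fS_m$ and $\xi\in\ZZ_\ell^\times$ a root of unity. By assumption $\ze^k\xi^{-1}$ is the $\ell'$-part of an eigenvalue of $\sigma$ on that space, but is not itself an eigenvalue. It does occur in the permutation representation, so it equals $1$. Thus $(\ze^{-1}w)^k$ acts as $\sigma$, and $W'w$ is linear.
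\end{proof}

\subsection{Fusion systems and centralisers}
For $w\in\GG$ consider the finite groups
$$T_w=\{t\in V/\La\mid wt=qt\},\qquad T_w^*=\{\tht\in V^*/\La^*\mid\tht\circ w=q\tht\}.$$
Identify $\QQ_\ell/\ZZ_\ell$ with the $\ell$-power roots of unity. Then $\tht_w(t):=\tht((q-w)t)$, computed with arbitrary lifts of $\tht$ and $t$, is a perfect pairing of $T_w^*$ with $T_w$. Put $\cT=\bigcup_wT_w$ and $\cT^*=\bigcup_wT_w^*$. For $t\in\cT$ the set $\GG_t=\{w\in\GG\mid t\in T_w\}$ is a coset of $W_t=C_W(t)$, and is a Levi by Lemma~\ref{lem:good}(a). Define $\GG_\tht$ and $W_\tht$ for $\tht\in\cT^*$ in the same way.

\begin{lem}   \label{lem:fusion}
 The $\cF$-classes of elements $s\in S$ correspond to the $W$-orbits of elements $t\in\cT$, in such a way that $s^{-1}$ corresponds to $-t$ and $C_\GG(s)$ to $\GG_t$. Moreover, there is a $W$-equivariant bijection $\cT\to\cT^*$, $t\mapsto\hat t$, with $\GG_{\hat t}=\GG_t$.
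\end{lem}

\begin{proof}
Let $X$ be the $\ell$-compact group of $(W,\La)$ and $\al$ the self-equivalence inducing $q\phi^{-1}$. Then $BX^{h\al}$ is a classifying space for $\cF$ \cite{BM07}. For a cyclic $\ell$-group $Q$, the $\cF$-classes of homomorphisms $Q\to S$ are thus the components of $\Map(BQ,BX)^{h\al}$ \cite{BLO}. The components of $\Map(BQ,BX)$ correspond to the $W$-orbits of homomorphisms $Q\to V/\La$ \cite{DW,Mo}. They are the classifying spaces of the centralisers, and so are simply connected by \cite[Thm~2]{KMS1}. Hence each $\al$-stable component contributes exactly one class, and the stable orbits are those in $\cT$. The centraliser of $t$ has Weyl group $W_t$, and $\al$ acts on it through the maps $qw^{-1}$ with $w\in\GG_t$. This gives the first claim.

Let $\LL=W_\LL w$ be a Levi. By Lemma~\ref{lem:good}(a), both $\{t\mid\LL\subseteq\GG_t\}$ and $\{\tht\mid\LL\subseteq\GG_\tht\}$ have cardinality the $\ell$-part of $\det(q-w\mid V^{W_\LL})$. By M\"obius inversion, $\{t\mid\GG_t=\LL\}$ and $\{\tht\mid\GG_\tht=\LL\}$ have the same size. As $N_W(\LL)/W_\LL$ acts freely on both, the second claim follows.
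\end{proof}

\subsection{Unipotent characters}
We recall the formalism used in \cite[\S5.1]{KMS3}. A spets $\HH$ has a set $\Uch(\HH)$ of unipotent characters. It depends only on the restriction of $\HH$ to $[V,W_\HH]$ and is compatible with direct products. Let $\cU(\HH)$ be the space with orthonormal basis $\Uch(\HH)$ for a \emph{bilinear} form, over a large enough field containing $\overline\QQ_\ell(x)$. Put $d(w)=\det(1-xw^{-1})^{-1}$, and define the polynomial $P_\HH$ by $P_\HH^{-1}=|W_\HH|^{-1}\sum_{w\in\HH}d(w)$. The Deligne--Lusztig characters $R_w^\HH\in\ZZ\Uch(\HH)$, $w\in\HH$, satisfy
$$\langle R_w^\HH,R_{w'}^\HH\rangle=|\{g\in W_\HH\mid\tw gw'=w\}|,\qquad R_w^\HH(1)=P_\HH\,d(w).$$
The degree of a unipotent character is that of its uniform projection, that is,
\begin{equation}   \label{eq:D}
 \cD_\HH:=\frac1{P_\HH}\sum_{\la\in\Uch(\HH)}\la(1)\la=\frac1{|W_\HH|}\sum_{w\in\HH}d(w)R_w^\HH.
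\end{equation}
For a $\ze$-split Levi $\LL$ of $\HH$ there is a Lusztig induction map $R_\LL^\HH$, with adjoint $\tw*R_\LL^\HH$, and $R_\LL^\HH(R_w^\LL)=R_w^\HH$. We use $\ze$-Harish-Chandra theory in the following form; see \cite{BMM93} for rational spetses, \cite{Ma95} for imprimitive ones, and \cite[\S4]{BMM14}, \cite[Thm~2.1]{Ma26} in general.

\begin{thm}   \label{thm:HC}
 For the $\ze$-split Levis $\LL$ of $\HH$ and the $\ze$-cuspidal pairs $(\KK,\kappa)$ of $\LL$ there is a $W_\HH$-equivariant family of isometries
 $I^\LL_{(\KK,\kappa)}:\ZZ\Irr(W_\LL(\KK,\kappa))\to\ZZ\Uch(\LL)$ such that:
 \begin{enumerate}[\rm(a)]
 \item $\ZZ\Uch(\LL)$ is the orthogonal sum of their images, taken over the $W_\LL$-classes of pairs;
 \item $R_\LL^\HH\circ I^\LL_{(\KK,\kappa)}=I^\HH_{(\KK,\kappa)}\circ\Ind$;
 \item $I^\LL_{(\KK,\kappa)}(\vhi)$ has degree $\kappa(1)P_\LL/(P_\KK f_\vhi)$. Here $f_\vhi$ is the Schur element for the parabolic subalgebra attached to $W_\LL(\KK,\kappa)$ of a $\ze$-cyclotomic Hecke algebra of the reflection group $W_\HH(\KK,\kappa)$.
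 \end{enumerate}
\end{thm}

The unipotent characters in the image of $I^\LL_{(\KK,\kappa)}$ form the \emph{series} of $(\KK,\kappa)$. The \emph{principal} series is the one with $\kappa$ trivial. A linear coset is a product of spetses of type $A$, with $x$ replaced by powers of $x/\ze$. For such a coset the $R_w$ span $\cU$, there is only one series, and its $\KK$ is a torus.

\section{Strong symmetry of Hecke algebras}   \label{sec:hecke}
In this section $W\le\GL(V)$ is any finite complex reflection group, with the notation of \S\ref{subsec:hecke}. Fix an invariant Hermitian form $(\ ,\ )$, linear in the first argument. For each reflection $s$ choose $\al_s\ne0$ orthogonal to its hyperplane.

\subsection{A flat connection}
Let $E=\CC W$ have basis $(e_w)$, and write $\mathsf L_g$ and $\mathsf R_g$ for left and right multiplication by $g$. We work on $V^\reg\times V^\reg$, with points $(z,y)$ and holomorphic coordinates $z$ and $\bar y$. Let $D$ be the diagonal matrix with entries $D_w=(z,wy)$. For a conjugation-invariant function $c$ on the set of reflections put
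$$\nabla_c=d-dD-\Omega,\qquad
 \Omega=\sum_sc(s)\big(\mathsf L_s\,d\log(z,\al_s)+\mathsf R_s\,d\log(\al_s,y)\big).$$
Let $(g,h)\in W\times W$ act by $(z,y)\mapsto(gz,hy)$ and $e_w\mapsto e_{gwh^{-1}}$. Set $c^\vee(s)=-c(s^{-1})$ and
$$u_{H,j}(c)=\exp\Big(\frac{2\pi i}{e_H}\Big(-j+\sum_{s\in\langle s_H\rangle\setminus\{1\}}c(s)\det(s)^j\Big)\Big).$$

\begin{lem}   \label{lem:conn}
 The following hold:
 \begin{enumerate}[\rm(a)]
 \item $\nabla_c$ is flat and $(W\times W)$-equivariant. So its fibre $M_c$ at a point $(y,y)$ is a $B(W)\times B(W)$-module under parallel transport.
 \item The action of the first factor satisfies $\prod_j(\bs_H-u_{H,j}(c))=0$.
 \item The standard bilinear form on $E$ identifies the dual of $\nabla_c$ with the pull-back of $\nabla_{c^\vee}$ under $(z,y)\mapsto(-z,y)$.
 \end{enumerate}
\end{lem}

\begin{proof}
The difference $D_{sw}-D_w$ is a non-zero multiple of $(z,\al_s)(\al_s,wy)$. So the entries of $\Omega$ are zero except for
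$$\Omega_{sw,w}=c(s)\,d\log(D_{sw}-D_w).$$
This gives equivariance and (c). It also gives $dD\wedge\Omega+\Omega\wedge dD=0$. The two halves of $\Omega$ commute, and each is a flat Knizhnik--Zamolodchikov form \cite[\S4]{BMR}, so $\Omega\wedge\Omega=0$. As all the forms are closed and $dD\wedge dD=0$, (a) follows.

For fixed $y$ the connection has a logarithmic pole along $H$, with residue $a_H=\sum_{s\in\langle s_H\rangle\setminus\{1\}}c(s)\mathsf L_s$. For small $c$ the fundamental solution on a transversal disc with coordinate $\xi$ is $F(\xi)\xi^{a_H}$, where $F$ is holomorphic with $F(0)=1$. This $F$ is unique, hence $s_H$-equivariant. Thus $\bs_H$ acts by a conjugate of $\mathsf L_{s_H}^{-1}\exp(2\pi ia_H/e_H)$, which is diagonalisable with eigenvalues $u_{H,j}(c)$. So (b) holds for small $c$, and then for all $c$ by analytic continuation.
\end{proof}

Unless stated otherwise, $B(W)$ acts through the first factor.

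\subsection{Recessive solutions}
The next lemma is a standard type of result in asymptotic integration. We include the proof because uniformity is essential.

\begin{lem}   \label{lem:ode}
 Let $N$ be a diagonal matrix with $N_1=0$ and $\Re N_w\ge\delta>0$ for $w\ne1$. Let $Q(r)$, $r\ge0$, be continuous, with zero diagonal and $\|Q(r)\|\le K/(\rho+r)$ for some $\rho>0$. Then $g'=(N+Q)g$ has a unique solution with $g(r)\to e_1$ as $r\to\infty$, and every bounded solution is a multiple of it. There is a constant $C=C(K,\delta)$ such that
 $$\|g(r)-e_1\|\le C/(\rho+r)\qquad\text{whenever }\rho+r\ge C.$$
 For fixed $K,\delta,\rho$, the solution depends holomorphically on holomorphic parameters, and continuously on $Q$ with respect to locally uniform convergence.
\end{lem}

\begin{proof}
Write $g=g_1e_1+g_\perp$. If $g$ is a bounded solution, then
$$g_\perp(r)=-\int_r^\infty e^{(r-r')N}(Qg)_\perp(r')\,dr'=O(1/(\rho+r)).$$
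As $Q$ has zero diagonal, $g_1'=O((\rho+r)^{-2})$, so $g_1$ has a limit $\beta$. Hence
$$g=\beta e_1-Jg,\qquad(Jg)(r)=\int_r^\infty e^{(r-r')N}Q(r')g(r')\,dr'.$$
On the interval $\rho+r\ge C\ge1$ use the norm $\sup\big(|g_1|+(\rho+r)^{1/2}\|g_\perp\|\big)$. Then $J$ has norm at most $K(2+\delta^{-1})C^{-1/2}$, which is at most $1/2$ for large $C$. So the equation has a unique solution, given by the Neumann series, and for $\beta=1$ its norm is at most~$2$. The two estimates above now give the stated bound, after enlarging $C$. The last assertions follow by dominated convergence in each term of the series.
\end{proof}

\begin{lem}   \label{lem:rec}
 There is a flat section $\Psi_c$ near $\{(-y,y)\mid y\in V^\reg\}$, invariant under the diagonal action of $W$, with the following property. For each $y$ it extends to an open cone of points $z$ around $-y$, on which $\Psi_c=e^{D_1}(e_1+O(1/|z|))$.
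\end{lem}

\begin{proof}
For regular $y$ and $w\ne1$ we have $\Re(y,wy)<(y,y)$. So we can choose a narrow convex open cone $U$ around $-y$, a neighbourhood $U'$ of $y$, and $\delta>0$, such that
$$|(v,\al_s)|\ge\delta|v|,\qquad\Re\big((v,wy')-(v,y')\big)\ge\delta|v|
 \qquad(v\in U,\ y'\in U',\ w\ne1).$$
Fix $v\in U$. On a ray $z+rv$ with $z\in U$, the equation $\nabla_c(e^{D_1}g)=0$ has the form in Lemma~\ref{lem:ode}, with $\rho=|z|$ and
\begin{equation}   \label{eq:Q}
 N_w=(v,wy')-(v,y'),\qquad Q(r)=\sum_sc(s)\mathsf L_s\frac{(v,\al_s)}{(z+rv,\al_s)}.
\end{equation}
We obtain a holomorphic function $g=e_1+O(1/|z|)$ on $U\times U'$ such that $\Psi=e^{D_1}g$ is flat along these rays.

Let $\xi$ be a constant vector field in $z$ or in $\bar y$. Since $\nabla_c$ is flat, $\nabla_\xi\Psi$ is also flat along the rays. We have
$$e^{-D_1}\nabla_\xi\Psi=\xi g+(\xi D_1-\xi D)g-\Omega(\xi)g.$$
Along a ray, $\xi g\to0$ by Cauchy's estimate, $\xi D=O(|z|)$, $\Omega(\xi)=O(1)$ and $g_\perp=O(1/|z|)$. So the right-hand side is bounded. Its $e_1$-coordinate tends to $0$, since $\xi D_1-\xi D$ is diagonal with first entry zero and $\Omega$ has zero diagonal. By Lemma~\ref{lem:ode} it vanishes, so $\Psi$ is flat.

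By the same lemma, $\Psi$ is determined by its asymptotics on any one ray in $U$. The local sections therefore do not depend on the choices. They glue, and the result is $W$-invariant.
\end{proof}

Any ray in direction $-y$ eventually enters the cone $U$. If it lies in $V^\reg$, the continuation of $e^{-D_1}\Psi_c$ along it is thus the solution of Lemma~\ref{lem:ode}. By Lemma~\ref{lem:conn}(c), $\Psi_c^*(z,y):=\Psi_{c^\vee}(-z,y)$ is a flat section of the dual connection near the diagonal. It has the same property for rays in direction $+y$, with $e^{-D_1}$ in place of $e^{D_1}$.

\subsection{The trace form}
Continue $\Psi_c$ from $(-y,y)$ to $(y,y)$ along $z=e^{\pm i\vartheta}y$, with $\vartheta$ running from $\pi$ to $0$. This gives vectors $\Psi_c^\pm\in M_c$ with $\Psi_c^-=\bpi\Psi_c^+$. Define
$$\tau_c(b)=\langle\Psi_c^*,\,b\Psi_c^+\rangle\qquad(b\in B(W)).$$

\begin{prop}   \label{prop:trace}
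 The following hold:
 \begin{enumerate}[\rm(a)]
 \item $\tau_c$ is a class function on $B(W)$.
 \item $\tau_{c^\vee}(b^{-1})=\tau_c(b\bpi)$ for all $b$.
 \item There is a section $\{b_w\}_{w\in W}$ of $B(W)\to W$, independent of $c$ and with $b_1=1$, such that the $b_w\Psi_c^+$ form a basis of $M_c$ and $\tau_c(b_w)=\delta_{w,1}$.
 \end{enumerate}
\end{prop}

\begin{proof}
Both $\Psi_c^+$ and $\Psi_c^*$ are $W$-invariant flat sections along the whole diagonal. So they are fixed by $(b',b')$ for all $b'\in B(W)$. Since $(b'bb'^{-1},1)=(b',b')(b,1)(b',b')^{-1}$, this proves (a).

The value $\tau_{c^\vee}(b^{-1})$ is the pairing of $b^{-1}\Psi^+_{c^\vee}$ at $z=y$ with $\Psi_c$ at $-z=-y$. Move $z$ to $-y$ through the upper half circle, rotating the loop $b$ with it. Then $-z$ moves to $y$ through the lower half circle. The pairing does not change, while $\Psi^+_{c^\vee}$ becomes $\Psi_{c^\vee}$ and $\Psi_c$ becomes $\Psi_c^-$. Moving $b$ to the other side gives $\langle\Psi_c^*,b\Psi_c^-\rangle=\tau_c(b\bpi)$, which is (b).

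For (c), take $\vartheta>0$ small and $z_0$ very close to $e^{i\vartheta}y$, so that $\Re(z_0,wy)<\Re(z_0,y)$ for $w\ne1$. Hyperplanes have real codimension two. So for generic $z_0$ all the rays $z_0-\RR_{\ge0}wy$ lie in $V^\reg$. The flat section $\mathsf L_w\Psi_c(w^{-1}z,y)$ is defined far out on the ray belonging to $w$. Continue it back to $z_0$ and then straight to $y$, and call the result $\Psi_w$. Then $\Psi_w=b_w\Psi_c^+$, where the braid $b_w$ is determined by the path. These braids have distinct images in $W$. Also $b_1=1$, since for $w=1$ the path is homotopic to the upper half circle.

Now move from $z_0$ to $\rho z_0$, with $\rho\to\infty$. Scaling shows that $\Psi_w$ is also obtained by continuation along the ray $\rho z_0-rwy$. On this ray $|(z,\al_s)|\ge\eps(\rho+r)$ for all $s$, with $\eps>0$ independent of $\rho$. Apply Lemma~\ref{lem:ode}, with $e_w$ in place of $e_1$, and apply it to $\Psi_c^*$ on the ray $\rho z_0+ry$. At the point $(\rho z_0,y)$ we get
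$$\Psi_w=e^{\rho(z_0,wy)}\big(e_w+O(1/\rho)\big),\qquad
 \Psi_c^*=e^{-\rho(z_0,y)}\big(e_1+O(1/\rho)\big).$$
So the $\Psi_w$ are linearly independent. The number $\langle\Psi_c^*,\Psi_w\rangle$ does not depend on $\rho$, and it tends to $\delta_{w,1}$ by the choice of $z_0$.
\end{proof}

\begin{prop}   \label{prop:par}
 Let $P\le W$ be parabolic, and let $\tau_c^P$ be the function obtained from $P$ and the restriction of $c$. Then $\tau_c(b)=\tau_c^P(b)$ for all $b\in B(P)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:trace}(a) and its proof, we are free to choose the base point. Take $y=y_0+y_1$, where $y_0$ has stabiliser $P$ and $y_1\in[V,P]$ is regular for $P$. Represent $b$ by a path $\ga$ in $[V,P]$ starting at $y_1$. After scaling we may assume that $|(v,\al_s)|\le\frac12|(y_0,\al_s)|$ for all points $v$ of $\ga$ and all $s\notin P$. Then $y_0+\ga$ represents the image of $b$ in $B(W)$.

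Rotate $z$ from $y$ to $iy$, and then move it to $z_\rho=i\rho y_0+iy_1$, where $\rho\ge1$. The braid $b$ is now represented by $i\rho y_0+i\ga$. For real $r$ we have
\begin{align*}
 (z_\rho+ry,\al_s)&=(i+r)(y_1,\al_s)&&\text{if $s\in P$},\\
 |(z_\rho+ry,\al_s)|&\ge\tfrac12|i\rho+r|\,|(y_0,\al_s)|&&\text{if $s\notin P$}.
\end{align*}
So all the lines $z_\rho+\RR y$ lie in $V^\reg$. The values of $\Psi_c^+$ and $\Psi_c^*$ at $z_\rho$ are obtained by continuation along the two halves of this line. This is clear for $\rho=1$, and follows for all $\rho$ by homotopy.

Let $\rho\to\infty$. In \eqref{eq:Q} the terms with $s\in P$ do not depend on $\rho$, and the others tend to zero. Moreover $\|Q(r)\|\le K/(1+r)$ uniformly in $\rho$. The limiting equation preserves the subspace $\CC P$ of $E$, and on it is the equation for $P$. By Lemma~\ref{lem:ode}, the vectors $e^{-D_1}\Psi_c^+$ and $e^{D_1}\Psi_c^*$ at $z_\rho$ converge to the corresponding vectors for $P$ at $iy_1$, which lie in $\CC P$.

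On the path $i\rho y_0+i\ga$ the connection form converges uniformly to
$$dD+\sum_{s\in P}c(s)\mathsf L_s\,d\log(z,\al_s).$$
This too preserves $\CC P$, where it is the connection form for $P$. The scalars $e^{\pm D_1}$ cancel in the pairing. So the constant $\tau_c(b)$ converges to $\tau_c^P(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The abelianisation of $B(W)$ is free on the classes of the $\bs_H$ \cite[\S2]{BMR}. The $u_{H,j}(c)$ take all values in $\CC^\times$ for which $\prod_ju_{H,j}=\prod_ju_{H,j}(0)$. So every ring homomorphism $A\to\CC$ has the form $u_{H,j}\mapsto\eta(\bs_H)u_{H,j}(c)$, for some $c$ and some linear character $\eta$ of $B(W)$.

By Lemma~\ref{lem:conn}(b) the specialised algebra $\cH_{c,\eta}$ acts on $M_c\otimes\eta$, and by the freeness theorem it has dimension $|W|$. Proposition~\ref{prop:trace}(c) shows that $\{b_w\}$ is a basis of $\cH_{c,\eta}$ and that $h\mapsto h\Psi_c^+$ is bijective. Applied to $c^\vee$, it shows that $\Psi_c^*$ generates the dual module. Hence $\eta\tau_c$ is a non-degenerate trace on $\cH_{c,\eta}$, and it is the coefficient of $b_1$ in the basis $\{b_w\}$.

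An element of $A$ that vanishes under no homomorphism $A\to\CC$ is an integer times a monomial. If it also becomes a unit under the specialisation to the group algebra over $\ZZ[e^{2\pi i/|W|}]$, that integer is $\pm1$. Apply this to the determinant of $\{b_w\}$ with respect to some $A$-basis. It follows that $\{b_w\}$ is an $A$-basis of $\cH(W,\bu)$.

Let $\tau$ be the coefficient of $b_1$ in this basis. It specialises to $\eta\tau_c$ for all $(c,\eta)$, so it is a trace. It also specialises to the usual trace of the group algebra. The preceding remark now applies to its Gram determinant, so $\tau$ is symmetrising.

Up to order, the parameters for $(c^\vee,\eta^{-1})$ are the inverses of those for $(c,\eta)$. Also $\tau_c(\bpi)=\tau_{c^\vee}(1)=1$. So Proposition~\ref{prop:trace}(b) gives \eqref{eq:dual} at every complex point, and hence over $A$. Thus $\tau$ is the canonical trace, and Definition~\ref{def:strong}(1) holds. Proposition~\ref{prop:par} gives (2) in the same way. Conjecture~\ref{conj} now follows from \cite[Thm~1.2]{KMS3}.
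\end{proof}

\section{Partial character tables for unipotent blocks}   \label{sec:table}
We return to the setting of \S\ref{subsec:cosets}. By Lemma~\ref{lem:fusion} we may replace $S/\cF$ by $\cT/W$. We write $P_t$ for $P_{\GG_t}$.

\subsection{The partial character table}   \label{subsec:table}

\begin{defn}   \label{def:val}
 To each $W$-class of pairs $\tht\in\cT^*$, $\la\in\Uch(\GG_\tht)$ we attach a character $\ga_{\tht,\la}$, whose value at $t\in\cT$ is the polynomial
 $$\ga_{\tht,\la}(t)=\frac1{|W_\tht|}\sum_{t_1\in Wt}\ \sum_{w\in\GG_\tht\cap\GG_{t_1}}
   \tht_w(t_1)\,\langle\la,R_w^{\GG_\tht}\rangle\,R_w^{\GG_{t_1}}(1).$$
\end{defn}

For a finite reductive group this is the character formula of Deligne and Lusztig combined with Jordan decomposition, up to a sign depending on $\tht$. For $\tht=0$ it is the formula of \cite[Cor.~5.4]{KMS3}. By \eqref{eq:D} the degree is $\ga_{\tht,\la}(0)=\la(1)P_\GG/P_{\GG_\tht}$. Thus we normalise the $x'$-part of the index of $\GG_\tht$ to have constant term~$1$. This may differ by a root of unity from the quotient of order polynomials, but does not in the setting of Conjecture~\ref{conj}.

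The following imitates the description of unipotent blocks in \cite{CE94}.

\begin{defn}   \label{def:block}
 Let $\HH$ be a Levi of $\GG$, and let $\la\in\Uch(\HH)$ lie in the series of $(\KK,\kappa)$. The \emph{core} of $\la$ is the $W$-class of $(W_\KK,\KK|_{[V,W_\KK]},\kappa)$. A set $\fb$ of cores determines the \emph{union of unipotent blocks} $B$ with
 $$\Irr(B)=\{\ga_{\tht,\la}\mid\text{the core of $\la$ lies in $\fb$}\},\qquad
   \dim(B)=\sum_{\chi\in\Irr(B)}\chi(0)^2.$$
 The same definitions, with $\GG_t$ in place of $\GG$ and the same $\fb$, give $B(t)$.
\end{defn}

If $\fb$ consists of the cores with $\kappa$ trivial, then $\la$ runs over the principal series of $\GG_\tht$. By Lemma~\ref{lem:fusion}, $B$ and $B(t)$ are then the principal blocks of \cite[Def.~6.7]{KMS1}.

\begin{exmp}
 In the setting of Conjecture~\ref{conj} we have $\cT=T_1$ and $\GG_t=W_t$. Also $\tht_w(t)=\tht_1(t)$, since $t\in T_w$ has a lift fixed by $w$. Let $\la$ be the principal series character labelled by $\vhi\in\Irr(W_\tht)$. By \eqref{eq:D} and Theorem~\ref{thm:HC},
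 $$\ga_{\tht,\la}(t)=\sum_{t_1\in Wt/W_\tht}\tht_1(t_1)\sum_{\psi\in\Irr(W_\tht\cap W_{t_1})}
   \langle\vhi,\Ind(\psi)\rangle\,\frac{f_{1_{W_{t_1}}}}{f_\psi},$$
 with Schur elements for the spetsial parameters. This is \cite[Def.~4.1]{KMS3}.
\end{exmp}

\subsection{Elliptic functions}
Call $\al\in\cU(\HH)$ \emph{elliptic} if $\tw*R_\LL^\HH\al=0$ for every proper $\ze$-split Levi $\LL$. Put $Z_\HH=\sum_wd(w)R_w^\HH$, where $w$ runs over the elliptic elements of $\HH$. Part~(b) of the next lemma is where Theorem~\ref{thm:A} is used.

\begin{lem}   \label{lem:ell}
 Let $\LL,\MM$ be $\ze$-split Levis of a spets $\HH$.
 \begin{enumerate}[\rm(a)]
 \item If $\al\in\cU(\LL)$ and $\beta\in\cU(\MM)$ are elliptic, then
  $$\langle R_\LL^\HH\al,R_\MM^\HH\beta\rangle=|W_\LL|^{-1}\sum_{g\in W_\HH,\ \tw g\MM=\LL}\langle\al,\tw g\beta\rangle.$$
 \item We have $\tw*R_\LL^\HH\cD_\HH=\cD_\LL$, and $Z_\HH$ is elliptic.
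 \end{enumerate}
\end{lem}

\begin{proof}
Let $\cY(\LL)$ be the set of triples $(\KK,\kappa,v)$, where $(\KK,\kappa)$ is a $\ze$-cuspidal pair of $\LL$ and $v\in W_\LL(\KK,\kappa)$. Theorem~\ref{thm:HC}(a) identifies $\cU(\LL)$ with the space of $W_\LL$-invariant functions on $\cY(\LL)\subseteq\cY(\HH)$. By Theorem~\ref{thm:HC}(b), $\tw*R_\LL^\HH$ is restriction of functions. Its adjoint is $R_\LL^\HH\al=|W_\LL|^{-1}\sum_{g\in W_\HH}\tw g\al$, where $\al$ is extended by zero.

For each triple there is a smallest $\ze$-split $\LL$ such that $\cY(\LL)$ contains it. Let $\cY^0(\LL)$ be the set of triples for which this is $\LL$. The elliptic elements of $\cU(\LL)$ are the functions supported on $\cY^0(\LL)$. Since these sets are disjoint, (a) follows.

By Theorem~\ref{thm:HC}(c), the value of $\cD_\LL$ at $(\KK,\kappa,v)$ is $\kappa(1)P_\KK^{-1}\sum_\vhi\vhi(v)/f_\vhi$, summed over $\vhi\in\Irr(W_\LL(\KK,\kappa))$. By Theorem~\ref{thm:A} and \eqref{eq:schur}, this is also the value of $\cD_\HH$. That is the first claim of (b). Let $Z'_\LL$ be the function equal to $|W_\LL|\cD_\LL$ on $\cY^0(\LL)$ and to zero elsewhere. Summing over all $\ze$-split Levis, we get
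$$\sum_\LL R_\LL^\HH Z'_\LL=|W_\HH|\cD_\HH=\sum_\LL R_\LL^\HH Z_\LL.$$
The second equality comes from \eqref{eq:D}, on sorting the $w\in\HH$ by the Levi in which they are elliptic. By induction on $|W_\HH|$ we conclude that $Z_\HH=Z'_\HH$, which is elliptic.
\end{proof}

\subsection{Block orthogonality}
Fix $\fb$. On each $\cU(\HH)$ let $\pr$ be the orthogonal projection onto the span of the characters with core in $\fb$. It commutes with $\ze$-split Lusztig induction and restriction. For a subset $\cC\subseteq\HH$ put $Z_\cC^\HH=\sum_{w\in\cC}d(w)R_w^\HH$.

A $W$-stable partition of $\GG$ into parts $\cC$ will be called \emph{adapted} if:
\begin{enumerate}[\rm(P1)]
\item the groups $T_w$, $T_w^*$ and their pairing depend only on the part $\cC$ containing $w$; we then write $T_\cC$, $T_\cC^*$ and $\tht_\cC$;
\item there is a $W$-invariant function $e$ on the set of parts such that, for $\HH=\GG_\tht$ with $\tht\in\cT^*$ and for all parts $\cC,\cC'\subseteq\HH$,
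\begin{equation}   \label{eq:P2}
 \langle\pr Z_\cC^\HH,Z_{\cC'}^\HH\rangle=e(\cC)\,|\{g\in W_\HH\mid\tw g\cC'=\cC\}|.
\end{equation}
\end{enumerate}

\begin{prop}   \label{prop:formal}
 Given an adapted partition, the sum $\sum_{\chi\in\Irr(B)}\chi(t)\chi(-t')$ is zero unless $t$ and $t'$ are $W$-conjugate. In that case it equals
 \begin{equation}   \label{eq:rhs}
  \frac{P_t^2}{|W_t|}\sum_{\cC\subseteq\GG_t}e(\cC)\,|T_\cC|.
 \end{equation}
\end{prop}

\begin{proof}
By (P1), each $\GG_\tht$ and each $\GG_t$ is a union of parts. Put $a_{\tht,t}(\cC)=\sum_{t_1\in Wt\cap T_\cC}\tht_\cC(t_1)$, a $W_\tht$-invariant function of $\cC\subseteq\GG_\tht$. Definition~\ref{def:val} says that
$$\Gamma_\tht(t):=\sum_{\la\in\Uch(\GG_\tht)}\ga_{\tht,\la}(t)\,\la
 =\frac{P_t}{|W_\tht|}\sum_{\cC\subseteq\GG_\tht}a_{\tht,t}(\cC)\,Z_\cC^{\GG_\tht}.$$
Using (P2), and then orthogonality of the characters of $T_\cC$, we find
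\begin{align*}
 \sum_{\chi\in\Irr(B)}\chi(t)\chi(-t')
 &=\sum_{\tht\in\cT^*}\frac{|W_\tht|}{|W|}\,\langle\pr\Gamma_\tht(t),\Gamma_\tht(-t')\rangle\\
 &=\frac{P_tP_{t'}}{|W|}\sum_\cC e(\cC)\sum_{\tht\in T_\cC^*}a_{\tht,t}(\cC)\,a_{\tht,-t'}(\cC)\\
 &=\frac{P_tP_{t'}}{|W|}\sum_\cC e(\cC)\,|T_\cC|\,|Wt\cap Wt'\cap T_\cC|.
\end{align*}
This vanishes if $Wt\ne Wt'$. Otherwise each of the $|W:W_t|$ elements of $Wt$ contributes equally, and we get \eqref{eq:rhs}.
\end{proof}

We now construct an adapted partition. For $w\in\GG$ let $\LL_w=C_W(V_w^0)w$. Write $C_W(V_w^0)=W_a\times W_b$, where $W_a$ is the product of those $w$-orbits of irreducible factors which give linear cosets. This decomposition depends only on $\LL_w$. Put $\BB_w=W_bw$, and let $\cC_w$ be the set of elliptic elements of $\BB_w$. Then $w\in\cC_w$. Every $w'\in\cC_w$ has $V_{w'}^0=V_w^0$, so $\LL_{w'}=\LL_w$ and $\cC_{w'}=\cC_w$. Thus the sets $\cC_w$ form a $W$-stable partition of $\GG$.

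\begin{prop}   \label{prop:adapted}
 The partition $\{\cC_w\}$ satisfies {\rm(P1)}, and $W_b$ fixes $T_w$ and $T_w^*$ pointwise. There is a $W$-invariant function $e$ such that \eqref{eq:P2} holds for all $\cC=\cC_w$, $\cC'=\cC_{w'}$ and all Levis $\HH$ containing $\BB_w$ and $\BB_{w'}$. In particular, the partition is adapted.
\end{prop}

\begin{proof}
Let $V'_w$ be the $w_{\ell'}$-stable complement of $V_w$. Then $\La=(\La\cap V_w)\oplus(\La\cap V'_w)$, and $q-w$ is invertible on the second summand. So $T_w$, $T_w^*$ and their pairing are determined by this decomposition and the action of $w$ on $V_w$.

By Lemma~\ref{lem:good}(b), no $v\in\cC_w$ has an eigenvalue with $\ell'$-part $\ze$ on $[V,W_b]$. Moreover all such $v$ agree on $V^{W_b}$. Hence $V_v=V_w\subseteq V^{W_b}$ and $V'_v=V'_w\supseteq[V,W_b]$, and $v$ agrees with $w$ on $V_w$. This proves the first sentence.

Put $e(\cC_w)=|W_b|^{-1}\langle\pr Z_{\BB_w},Z_{\BB_w}\rangle$. The element $w$ is elliptic in the $\ze$-split Levi $\LL=\LL_w\cap\HH$ of $\HH$. As $W_b\le W_\HH$, we have $\LL=(W_a'\times W_b)w$ with $W_a'=W_a\cap W_\HH$, and $W_a'w$ is linear. Under the identification $\cU(\LL)=\cU(W_a'w)\otimes\cU(\BB_w)$ we have
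$$Z_\cC^\LL=R_w^{W_a'w}\otimes Z_{\BB_w},\qquad\pr=\mathrm{id}\otimes\pr.$$
The second formula holds because the only series of a linear coset belongs to a torus.

The first factor of $Z_\cC^\LL$ is elliptic. Indeed, the $\ze$-split Levis of $W_a'w$ are linear, so their spaces are spanned by Deligne--Lusztig characters, and no conjugate of $w$ lies in a proper one. The second factor is elliptic by Lemma~\ref{lem:ell}(b). So $Z_\cC^\LL$ and $\pr Z_\cC^\LL$ are elliptic.

Suppose that $\cC'$ gives the same Levi $\LL$. Then $V_{w'}^0=V_w^0$, since both are the $\ze$-eigenspace of $\LL$ on $V^{W_\LL}$. So $\cC'$ has the same group $W_b$, and we may choose $w'\in W_a'w$. Now $\langle R_w^{W_a'w},R_{w'}^{W_a'w}\rangle$ counts the $g\in W_a'$ with $\tw gw'=w$, that is, with $\tw g\cC'=\cC$. If there is such a $g$, the second tensor factors for $\cC$ and $\cC'$ coincide. As $W_b$ stabilises $\cC'$, it follows that
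$$\langle\pr Z_\cC^\LL,Z_{\cC'}^\LL\rangle=e(\cC)\,|\{g\in W_\LL\mid\tw g\cC'=\cC\}|.$$
Finally $\pr Z_\cC^\HH=R_\LL^\HH(\pr Z_\cC^\LL)$. So Lemma~\ref{lem:ell}(a) turns this formula into \eqref{eq:P2}, for arbitrary $\cC'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Propositions~\ref{prop:formal} and~\ref{prop:adapted}, it remains to identify \eqref{eq:rhs} with $\dim(B(t))$. The parts contained in $\GG_t$ form a partition of $\GG_t$. If $\cC_w\subseteq\GG_t\cap\GG_\tht$, then this Levi contains $\BB_w$. So by Proposition~\ref{prop:adapted} the partition is adapted for $\GG_t$, with the same function $e$. Apply Proposition~\ref{prop:formal} to $\GG_t$, with both elements equal to $0$. It shows that $\dim(B(t))$ is given by \eqref{eq:rhs}.
\end{proof}

\section{The spetses $G_{24}$, $G_{29}$ and $G_{34}$ at bad primes}   \label{sec:bad}
By \cite[Prop.~2.6]{KMS1}, the irreducible spetsial groups that are not rational and for which $\ell$ is not very good are $G_{24}$ at $\ell=2$, $G_{29}$ at $\ell=5$ and $G_{34}$ at $\ell=7$. Let $\GG=(W,\La)$ be one of these. All $W_t$ and $W_\tht$ are reflection groups \cite[Prop.~2.3]{KMS1}, so Definition~\ref{def:val} still makes sense. We work with $\cT/W$ throughout.

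For $G_{24}$, let $\Irr(B_0)$ consist of all $\ga_{\tht,\la}$ except the unipotent characters that vanish on $\cT\setminus\{0\}$; compare \cite{S19} and \cite[\S5.3]{KMS3}.

In the other two cases $V$ has dimension $\ell-1$, and $Z(W)$ consists of all the roots of unity in $\ZZ_\ell$. A Sylow $\ell$-subgroup is generated by an element $h$ of order $\ell$, which acts irreducibly on $V$. Hence $C_W(h)=\langle h\rangle\times Z(W)$, and $h$ normalises no proper non-trivial parabolic subgroup. The stabiliser of a non-zero $t$ or $\tht$ is either a parabolic $\ell'$-subgroup or a reflection subgroup $\fS_\ell$ (see the proof of \cite[Prop.~2.3]{KMS1}). In the latter case the associated coset is the linear coset $\ze\fS_\ell$. Let $\Irr(B_0)$ consist of the $\ga_{\tht,\la}$ with $\la$ in the principal series, together with the $\ze$-cuspidal constituents of $R^\GG_{\ze h}$. For $G_{29}$ with $\ze=1$, the latter are the five cuspidal characters tabulated in \cite[\S5.4]{KMS3}.

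Suppose that $t\ne0$, and that $\ell=2$ or $W_t=\fS_\ell$. Then $\GG_t$ is of classical type, and a finite group of this type has only one unipotent $\ell$-block (see \cite{CE04}). We define $\dim(B_0(t))$ by the generic formula for its dimension,
\begin{equation}   \label{eq:class}
 \dim(B_0(t))=|W_t|^{-1}\sum_{w\in\GG_t}|T_w|\,R_w^{\GG_t}(1)^2.
\end{equation}
For the remaining $t\neq 0$, the block $B_0(t)$ is as in Definition~\ref{def:block}, and $B_0(0)=B_0$.

\begin{thm}   \label{thm:bad}
 In these three cases, $\sum_{\chi\in\Irr(B_0)}\chi(t)\chi(-t')$ equals $\dim(B_0(t))$ if $t,t'\in\cT$ are $W$-conjugate, and is zero otherwise.
\end{thm}

\begin{proof}
The case $t=t'=0$ is a tautology. If $\pr$ is the identity, the partition into singletons is adapted, with $e(\{w\})=d(w)^2$, and \eqref{eq:rhs} becomes \eqref{eq:class}. This settles $G_{24}$, since the omitted characters contribute only when $t=t'=0$.

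Let $W$ be $G_{29}$ or $G_{34}$, and let $\eps$ be a primitive $\ell$th root of unity. The polynomial $P_\GG$ has a simple zero at $\ze\eps$, and only the conjugates of $\ze h$ have this eigenvalue. By \eqref{eq:D}, the value of $P_\GG\cD_\GG$ at $x=\ze\eps$ is a non-zero multiple of $R_{\ze h}^\GG$. For a proper $\ze$-split Levi $\LL$, the quotient $P_\GG/P_\LL$ vanishes at $\ze\eps$. So $R_{\ze h}^\GG$ is elliptic by Lemma~\ref{lem:ell}(b).

Next let $(\KK,\kappa)$ be a $\ze$-cuspidal pair with $1\ne W_\KK\ne W$. Modulo a prime above $\ell$, the value of a Schur element $f_\vhi$ at $\ze\eps$ is congruent to its value $|W_\GG(\KK,\kappa)|/\vhi(1)$ at $\ze$. This is prime to $\ell$. By Theorem~\ref{thm:HC}(c), the degrees in this series vanish at $\ze\eps$. Hence $\pr R_{\ze h}^\GG=R_{\ze h}^\GG$, where $\pr$ is the projection defined by $B_0$.

Partition $\GG$ into three kinds of parts:
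\begin{enumerate}[\rm(i)]
\item for each proper $\ze$-split Levi $\LL$, the set $\cC$ of its elliptic elements;
\item the singletons $\{w\}$ with $w$ conjugate to $\ze h$;
\item the set $\cC_0$ of all remaining elements, which are those with $T_w=0$.
\end{enumerate}
In (i) the elements have $\ell'$-order, $V_w=V^{W_\LL}$ and $V'_w=[V,W_\LL]$. So (P1) holds, and $\LL$ is a $\ze$-split Levi of every $\HH=\GG_\tht$ containing $\cC$. Moreover $Z_\cC^\HH=R_\LL^\HH Z_\LL$. In (ii), $R_w^\HH$ is elliptic and fixed by $\pr$, both for $\HH=\GG$ and for $\HH=\ze\fS_\ell$. The part (iii) occurs only for $\HH=\GG$. There $Z^\GG_{\cC_0}$ is orthogonal to $R_{\ze h}^\GG$, and it is elliptic because it differs from $Z_\GG$ by a multiple of $R_{\ze h}^\GG$. By Lemma~\ref{lem:ell} the partition is adapted, with $e$ equal to
$$|W_\LL|^{-1}\langle\pr Z_\LL,Z_\LL\rangle,\qquad d(w)^2,\qquad
 |W|^{-1}\langle\pr Z^\GG_{\cC_0},Z^\GG_{\cC_0}\rangle$$
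in the three cases. So Proposition~\ref{prop:formal} applies.

If $W_t$ is an $\ell'$-group, then \eqref{eq:rhs} equals $\dim(B_0(t))$ as in the proof of Theorem~\ref{thm:B}. If $W_t=\fS_\ell$, then all $\ze$-split Levis of $\GG_t$ are linear. So $e(\cC)=\sum_{w\in\cC}d(w)^2$ for all $\cC\subseteq\GG_t$, and \eqref{eq:rhs} equals \eqref{eq:class}.
\end{proof}

\end{document}
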